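# Classification of Compact Group Actions on Nuclear C\*-Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all actions of a compact metrizable group on separable nuclear C\*-algebras, noncommutative principal bundles included, up to tensoring with the trivial action on $\mathcal O_\infty\otimes\mathbb K$. We assume no outerness, freeness, simplicity, or universal coefficient theorem. The invariant consists of a system of ideal lattices and a compatible form of equivariant KK-theory. With $\mathcal O_2$ in place of $\mathcal O_\infty$ the lattices alone suffice, and for finite groups they come down to the primitive ideal spaces of finitely many twisted crossed products.

## 1 Introduction

Principal bundles over a compact space can be told apart by topological data. One would like the same to hold for their noncommutative counterparts, the free actions of a compact group $G$ on C\*-algebras. Schwieger and Wagner described these actions by cocycles, first for Abelian groups [17], then for cleft actions [18], and finally in general [19]. Their factor systems extend Wassermann's dual 2-cocycles for ergodic actions [22]. Comparing two factor systems, however, means solving nonlinear equations in unitary groups over the fixed point algebra. Our aim is a classification by invariants of a topological nature.

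For the trivial group the model result is due to Kirchberg [12], with complete proofs by Gabe [4, 5]. After tensoring with $\mathcal O_\infty\otimes\mathbb K$, a separable nuclear C\*-algebra is determined by its primitive ideal space and its ideal-related KK-theory. Gabe and Szabó [6] proved an equivariant version for isometrically shift-absorbing actions on simple algebras. For compact groups Izumi [9] showed that this covers the faithful minimal actions with Kirchberg fixed point algebra. Pagliero and Szabó [15] treated non-simple algebras for actions that are isometrically shift-absorbing and $\mathcal O_2$-stable. A stably finite counterpart for strongly outer actions of discrete groups was recently given in [23]. Each of these dynamical theorems requires a strong form of outerness. By contrast, Jones classified all actions of finite groups on the hyperfinite $\mathrm{II}_1$ factor, outer or not [10].

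Outerness fails for the most basic noncommutative principal bundles. For irrational $\theta$, the gauge action of $\mathbb T^2$ on the quantum torus $A_\theta$ yields a cleft action on $A_\theta\otimes\mathcal O_2$. This algebra is simple and zero in $KK^G$. Yet the system remembers $\theta$, because $A_\theta$ is the relative commutant of the fixed points. On a non-simple algebra an action may moreover be inner on some subquotients and outer on others. A general classification therefore needs a new invariant.

We propose the *ideal system* $\mathcal I_A$, which records the ideal lattice of $(A\otimes D)^G$ as a functor of an auxiliary $G$-algebra $D$. For arbitrary actions on separable nuclear C\*-algebras $A$ and $B$ we prove:

- $A\otimes\mathcal O_2\otimes\mathbb K$ and $B\otimes\mathcal O_2\otimes\mathbb K$ are equivariantly isomorphic if and only if $\mathcal I_A\cong\mathcal I_B$ (Corollary 4.4).
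- $A\otimes\mathcal O_\infty\otimes\mathbb K$ and $B\otimes\mathcal O_\infty\otimes\mathbb K$ are equivariantly isomorphic if and only if there is a $KK^G$-equivalence over some isomorphism $\mathcal I_A\cong\mathcal I_B$ (Theorem 5.5).

Both results have unital versions. For actions that are free on central sequences, the ideal system is just the $G$-space $\operatorname{Prim}A$. For finite groups it reduces, up to Morita equivalence, to finitely many lattices. For general actions of infinite groups we do not know such a reduction.

Our strategy is Kirchberg's, who introduced cones of completely positive maps into classification. Theorem 3.4 adapts a separation argument of Kirchberg and Rørdam [13]. Section 4 follows the route of [4], and the stable uniqueness argument in Section 5 goes back to [3, 7]. The main new step is Theorem 3.5, an equivariant selection theorem in the spirit of Michael's. It realizes every morphism of ideal systems by a correspondence, and it is what makes outerness unnecessary.

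Section 2 fixes notation. Section 3 introduces ideal systems and relates them to completely positive maps. In Section 4 we turn these maps into homomorphisms, and in Section 5 we prove the classification. Section 6 computes the invariant and gives examples.

## 2 Preliminaries and Notations

Let $G$ be a compact metrizable group. A *$G$-algebra* is a C\*-algebra $A$, possibly non-unital, with a continuous action of $G$. We write $P_0:A\to A^G$ for the Haar average and $\cong$ for equivariant isomorphism. The action is *free* if $A^G$ is a full corner of $A\rtimes G$.

Homomorphisms are equivariant \*-homomorphisms, not necessarily unital. Completely positive (c.p.) maps are equivariant unless we say otherwise. Approximate units, including quasicentral ones, are chosen invariant. Ideals are closed, $\langle x\rangle$ is the ideal generated by $x$, and $y_-$ is the negative part of a selfadjoint element $y$.

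Tensor products are maximal and carry the diagonal action. The action on $\mathbb K$, $\mathcal O_2$, and $\mathcal O_\infty$ is trivial. A map on one tensor factor and its amplification by the identity are denoted by the same symbol. We use the following facts.

- If $R_1$ is nuclear, each ideal of $R_1\otimes R_2$ is the closed sum of the ideals $K_1\otimes K_2$ it contains. In the separable case $\operatorname{Prim}(R_1\otimes R_2)=\operatorname{Prim}R_1\times\operatorname{Prim}R_2$. See [1, Section 2].
- We have $\mathcal O_2\cong\mathcal O_2^{\otimes\infty}\cong\mathcal O_2\otimes\mathcal O_\infty$ and $\mathcal O_\infty\cong\mathcal O_\infty^{\otimes\infty}$. There is a non-unital embedding $\mathcal O_2\to\mathcal O_\infty$, and $\mathbb C\to\mathcal O_\infty$ is a KK-equivalence. See [16].

A *bimodule* from $A$ to $C$ is an equivariant Hilbert $C$-module $X$ with a possibly degenerate homomorphism $\sigma:A\to\mathcal L(X)$. Its *coefficients* are the c.p. maps $\varphi_\xi=\langle\xi,\sigma(\cdot)\xi\rangle$ for $\xi\in X^G$. We call $X$ a *correspondence* if $X^G$ generates $X$ as a right module. This is automatic when the action on $C$ is free.

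For a correspondence we have $X=X^G\otimes_{C^G}C$ and $\mathbb K(X)^G=\mathbb K(X^G)$. Invariant generators of $X$ also generate $X^G$ over $C^G$, by averaging. If countably many suffice, Kasparov's stabilization theorem for $X^G$ gives $X\oplus\ell^2(C)\cong\ell^2(C)$. A closed invariant submodule $X_0$ is generated by the invariant vectors $\mathbb K(X_0)^GX^G$. Hence a tensor product of correspondences is generated by vectors $\xi\otimes\eta$ with $\xi,\eta$ invariant, and $\varphi_{\xi\otimes\eta}=\varphi_\eta\circ\varphi_\xi$.

We write $B_\infty$ for the algebra of bounded sequences in $B$ with norm-continuous orbit, modulo null sequences. The constant embedding is $\iota:B\to B_\infty$. Bounded sequences of invariant multipliers of $B$ act on $B_\infty$, and we call them *sequence multipliers*. Each map $r:\mathbb N\to\mathbb N$ with $r(n)\to\infty$ gives a *reparametrization* $r^*:B_\infty\to B_\infty$ with $r^*\iota=\iota$. By the usual *diagonal argument*, countably many \*-polynomial equations with coefficients in $B_\infty$ have a solution in a given ball of $B_\infty^G$ as soon as every finite subsystem has approximate solutions there.

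## 3 Ideal Systems

**Definition 3.1.**

1. A *test algebra* is a separable unital $G$-algebra. The *ideal system* $\mathcal I_A$ of a $G$-algebra $A$ assigns to each test algebra $D$ the lattice $\mathcal I_A(D)$ of ideals of $(A\otimes D)^G$. To a homomorphism $f:D\to D'$ it assigns the map $f_*$ that sends $J$ to the ideal generated by $f(J)$.
2. A *morphism* $\Psi:\mathcal I_A\to\mathcal I_C$ is a family of maps $\mathcal I_A(D)\to\mathcal I_C(D)$ that preserve arbitrary suprema and commute with all $f_*$.
3. A c.p. map $\varphi:A\to C$ is *$\Psi$-preserving* if $\varphi(J)\subseteq\Psi(J)$ for all $D$ and all $J\in\mathcal I_A(D)$.

A homomorphism $\theta:A\to C$ induces a morphism $\theta_*$, where $\theta_*(J)$ is the ideal generated by $\theta(J)$. For a correspondence $X$ we let $X_*(J)$ be the ideal generated by all $\varphi_\xi(J)$. If $Q$ is simple and nuclear with trivial action, we identify $\mathcal I_A$ and $\mathcal I_{A\otimes Q}$ via $J\mapsto J\otimes Q$. Sums and bounded pointwise limits of $\Psi$-preserving maps are $\Psi$-preserving.

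**Lemma 3.2.** *Let $\Psi:\mathcal I_A\to\mathcal I_C$ be a morphism and $X$ a bimodule from $A$ to $C$.*

1. *The vectors $\xi\in X^G$ with $\Psi$-preserving coefficient form a closed $C^G$-submodule.*
2. *If $X$ is a correspondence and $K\in\mathcal I_C(D)$, then the elements $x\in(A\otimes D)^G$ with $\varphi_\xi(x)\in K$ for all $\xi\in X^G$ form an ideal.*
3. *If $A\xi C$ is total in $X$ for some $\xi\in X^G$ with $\Psi$-preserving coefficient, then $X$ is a correspondence and $X_*\le\Psi$.*

*Proof.* 1. The map $2\varphi_\xi+2\varphi_\eta-\varphi_{\xi+\eta}=\varphi_{\xi-\eta}$ is c.p. and ideals are hereditary. This gives closure under sums, and the rest is clear.

2. The Hilbert $(C\otimes D)^G$-module $Z=(X\otimes_C(C\otimes D))^G$ is generated by $X^G$. By polarization, the set in question is the kernel of the action on $Z/ZK$.

3. For a finite-dimensional representation $U$ let $f:D\to D'=D\otimes\mathcal L(\mathbb C\oplus U)$ be the upper left corner embedding. Consider invariant rows $a\in A\otimes\mathcal L(U,\mathbb C)$ and invariant columns $c\in C\otimes\mathcal L(\mathbb C,U)$. As $U$ varies, the vectors $\eta=a\xi c$ are dense in $X^G$. For $x\in J$ we have
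$$f(\varphi_\eta(x))=c^*\varphi_\xi\bigl(a^*f(x)a\bigr)c\in\Psi(f_*J)=f_*\Psi(J).$$
Hence $\varphi_\eta(x)\in\Psi(J)$.

Now take $D=\mathbb C$. Since $aa^*\in f(A^G)$, we have $a^*a\in f_*(A^G)$. So the Gram matrix $\varphi_\xi(a^*a)$ of the row $a\xi$ lies in the lower right corner of $f_*(C^G)$. That corner is the closed span of products $cc'^*$ of invariant columns. Thus $a\xi$ is a limit of sums of rows $(a\xi c)c'^*$, and $X^G$ generates $X$. ∎

### 3.1 Approximation of Completely Positive Maps

Let $V$ be a finite-dimensional invariant real space of selfadjoint elements of $A$. Choose a basis $a_1,\dots,a_n$ on which $G$ acts by orthogonal matrices. Let $D_V$ be the universal unital C\*-algebra on selfadjoint elements $d_1,\dots,d_n$ with $\sum d_k^2\le1$, and let $G$ act on the $d_k$ by the same matrices. Put
$$y_V:=\sum_k a_k\otimes d_k\in(A\otimes D_V)^G,\qquad x_V:=(y_V)_-.$$
Every invariant element of $V\otimes D_{\mathrm{sa}}$ is a positive multiple of $f(y_V)$ for some unital homomorphism $f:D_V\to D$.

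Given a covariant representation $(\pi,H)$ of $C$ and a homomorphism $f:D\to\pi(C)'$, we write $\rho_f$ for the resulting representation of $(C\otimes D)^G$ on $H^G$.

**Lemma 3.3.** *There is a constant $k_V$ with the following property. Every real functional $\ell$ of norm at most one on the space of equivariant linear maps $V\to C_{\mathrm{sa}}$ has the form*
$$\ell(\varphi)=\langle\zeta,\rho_f(\varphi(y_V))\zeta\rangle,$$
*where $\zeta$ is an invariant cyclic vector of a covariant representation $\pi$ of $C$, $\|\zeta\|^2\le k_V$, and $f:D_V\to\pi(C)'$ is a homomorphism.*

*Proof.* By the Hahn–Banach theorem, $\ell(\varphi)=\sum_k\ell_k(\varphi(a_k))$ with hermitian functionals $\ell_k$ whose norms are bounded in terms of $V$. Let $\omega$ be the Haar average of $\sum_k|\ell_k|$. Averaging the tensor $\sum a_k\otimes\ell_k$ does not change $\ell$, and afterwards $-\omega\le\ell_k\le\omega$.

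In the GNS representation of $\sqrt n\,\omega$ we therefore have $\ell_k=\langle\zeta,\pi(\cdot)t_k\zeta\rangle$ for unique selfadjoint $t_k\in\pi(C)'$, and $\|t_k\|\le n^{-1/2}$. By uniqueness $\sum a_k\otimes t_k$ is invariant. Put $f(d_k)=t_k$. ∎

For a c.p. map $\varphi:A\to C$ this formula implies
$$\ell(\varphi)\ge-\langle\zeta,\rho_f(\varphi(x_V))\zeta\rangle.\tag{1}$$

**Theorem 3.4.** *Let $X$ be a correspondence from $A$ to $C$. Let $\varphi:A\to C$ be a c.p. contraction with $\varphi(J)\subseteq X_*(J)$ for all $D$ and $J$. Then $\varphi$ is a pointwise limit of finite sums $\sum_i\varphi_{\xi_i}$ with $\xi_i\in X^G$ and $\|\sum_i\langle\xi_i,\xi_i\rangle\|\le1$.*

*Proof.* Fix $V$, and let $\ell$ as in Lemma 3.3 be non-negative on all coefficients of $X$. The vectors $\xi\otimes\zeta$ with $\xi\in X^G$ are dense in $(X\otimes_CH)^G$, and
$$\ell(\varphi_\xi)=\langle\xi\otimes\zeta,\,y_V(\xi\otimes\zeta)\rangle.$$
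So $y_V$ acts positively on $(X\otimes_CH)^G$, and $\langle x_V\rangle$ acts as zero. Testing on $\xi\otimes\zeta'$ with $\zeta'\in H^G$ shows that $\rho_f$ annihilates $X_*\langle x_V\rangle$. This ideal contains $\varphi(x_V)$, so $\ell(\varphi)\ge0$ by (1). By the Hahn–Banach theorem, $\varphi|_V$ is a limit of sums of coefficients.

To obtain the bound, let $e$ run through an approximate unit of $A$. Apply what we have shown to $eVe+\mathbb Re^2$ and replace $\xi_i$ by $\sigma(e)\xi_i$. Then $\sum\langle\xi_i,\xi_i\rangle$ is close to the contraction $\varphi(e^2)$, and a slight rescaling finishes the proof. ∎

### 3.2 Realization of Morphisms

**Theorem 3.5.** *Let $A$ and $B$ be separable $G$-algebras with $A$ nuclear. Every morphism $\Psi:\mathcal I_A\to\mathcal I_B$ equals $X_*$ for a separable correspondence $X$.*

*Proof.* Let $A^+$ be the unitization. Intersection with $(A\otimes D)^G$ sends $J\in\mathcal I_{A^+}(D)$ to the ideal generated by $JA^G$, so it defines a morphism $\mathcal I_{A^+}\to\mathcal I_A$. Composing $\Psi$ with it, we may assume that $A$ is unital.

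Choose spaces $V_1\subseteq V_2\subseteq\cdots$ as above that contain $1$ and have dense union in $A_{\mathrm{sa}}$. Write $D_n,y_n,x_n,k_n$ for the associated data. For a c.p. map $\varphi:A\to B$ put
$$\delta_n(\varphi):=\operatorname{dist}\bigl(\varphi(x_n),\Psi\langle x_n\rangle\bigr).$$

If all $\delta_n(\varphi)$ vanish, then $\varphi$ is $\Psi$-preserving. To see this, let $x\in(A\otimes D)^G$ be positive, and let $y\in V_n\otimes D_{\mathrm{sa}}$ be invariant with $\|x-y\|<\varepsilon$. Then $x'=(\varepsilon-y)_-$ lies in $\langle x\rangle$ and within $2\varepsilon$ of $x$. It is a multiple of some $f(x_n)$, so naturality gives $\varphi(x')\in\Psi\langle x'\rangle\subseteq\Psi\langle x\rangle$.

*Step 1: maps into a von Neumann algebra.* Let $H_0$ be a separable non-degenerate covariant representation of $B$, and let $\pi$ be its amplification on $H=H_0\otimes\ell^2\otimes L^2(G)$. We regard $H_0$ as a subrepresentation of $H$. Put $M=\pi(B)''$ and $N=M'$, and let $N_c\subseteq N$ consist of the elements with norm-continuous orbit.

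Since $\Psi$ is natural and preserves suprema, there is a unique ideal $J$ of $(A\otimes N_c)^G$ such that
$$f(x)\in J\iff\rho_f(\Psi\langle x\rangle)=0\tag{2}$$
for all test algebras $D$, all $f:D\to N_c$, and all $x\in(A\otimes D)^G$. Indeed, use (2) as the definition for inclusions of test algebras $D\subseteq N_c$.

We claim that there is a covariant representation $L$ of $A\otimes N_c$, extending normally to $N$, such that $J$ is the kernel of the action on $L^G$.

Let $E_n=(V_n\otimes N_{\mathrm{sa}})^G$, and consider the convex cone $E_n^+=\{y\in E_n:y_-\in J\}$. After scaling, a bounded strongly convergent sequence in $E_n^+$ has the form $f_m(y_n)\to f(y_n)$. Then $\rho_{f_m}\to\rho_f$ strongly, so (2) shows that the limit lies in $E_n^+$. By the Krein–Šmulian theorem, $E_n^+$ is weak\* closed.

Each $y\in E_n\setminus E_n^+$ is thus separated from $E_n^+$ by a normal functional. As $E_n$ contains the unit, this functional extends to a positive functional $\lambda$ on $(A\otimes N_c)^G/J$ with $\lambda(y)<0$. Since $1\otimes N^G_{\mathrm{sa}}\subseteq E_n$, the restriction of $\lambda P_0$ to $N_c$ is normal. Hence the GNS representation of $\lambda P_0$ extends normally to $N$, and $J$ annihilates its invariant vectors. Let $L$ be the sum of all these representations. The action of the quotient by $J$ on $L^G$ detects positivity on the dense unital subspace $\bigcup E_n$. It is therefore isometric, which proves the claim.

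Call $\psi:A\to M$ *admissible* if $\psi=T^*(\cdot)T$ for a bounded equivariant $N$-linear operator $T:H\to L$. We extend $\psi$ by $a\otimes t\mapsto\psi(a)t$, so that
$$\langle\zeta,\psi(x)\zeta\rangle=\langle T\zeta,xT\zeta\rangle,\qquad x\in(A\otimes N_c)^G,\ \zeta\in H^G.\tag{3}$$
This vanishes for $x\in J$.

Let $p_\zeta\in N^G$ be the projection onto $\overline{M\zeta}$. The images of $\zeta$ under all bounded $N$-linear operators are dense in $p_\zeta L$. By averaging, the vectors $T\zeta$ with $T$ equivariant are dense in $p_\zeta L^G$. If $q=\bigvee_\zeta p_\zeta$, then $1-q$ annihilates $H^G$, and (2) with $D=\mathbb C$ gives $1\otimes(1-q)\in J$. So as $T$ and $\zeta$ both vary, the vectors $T\zeta$ are total in $L^G$.

*Step 2: approximation.* We show that for admissible $\psi$ there is a bounded net of c.p. maps $\psi_i:A\to B$ with $\pi\psi_i\to\psi$ pointwise weakly and $\delta_n(\psi_i)\to0$ for all $n$.

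Write $M=zB^{**}$ with a central projection $z$. By nuclearity and Kaplansky's theorem, $\psi$ is the pointwise weak\* limit in $B^{**}$ of a bounded net of non-equivariant c.p. maps into $B$. Let $\psi_i$ be their averages over $G$. In a covariant representation, convolution by a continuous function on $G$ is normal. Hence $\psi_i\to\psi$ weakly in every covariant representation, first on each $V_n$ and then on $A$.

Let $\omega$ be a state of $(B\otimes D_n)^G$ that vanishes on $\Psi\langle x_n\rangle$, and let $H'$ be the GNS space of $\omega P_0$. Choose an $M$-linear isometry $S_0:zH'\to H_0\otimes\ell^2$. Then $(S\eta)(g)=gS_0g^{-1}\eta$ defines an equivariant $M$-linear isometry $zH'\to H$. It carries the action of $D_n$ to a homomorphism $f:D_n\to N_c$ with $\rho_f(\Psi\langle x_n\rangle)=0$. By (2) and (3), $\omega(\psi_i(x_n))\to0$.

So $\psi_i(x_n)$ tends weakly to zero modulo $\Psi\langle x_n\rangle$. Passing to convex combinations gives convergence in norm.

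*Step 3: correction.* Let $\varphi:A\to B$ be c.p., let $n,m\in\mathbb N$, and let $\varepsilon>0$. Let $\mathcal S$ be the convex set of c.p. maps $\varphi'$ with $\delta_j(\varphi')<\varepsilon$ for all $j\le m$. We claim that some $\varphi'\in\mathcal S$ satisfies
$$\|(\varphi'-\varphi)|_{V_n}\|\le k_n\delta_n(\varphi)+\varepsilon.\tag{4}$$

Otherwise there is a functional $\ell$ of norm one with $\ell(\varphi')\ge\ell(\varphi)+k_n\delta_n(\varphi)+\varepsilon$ for all $\varphi'\in\mathcal S$. Represent $\ell$ by $(H_0,\zeta,f)$ as in Lemma 3.3, and apply Step 1 to $H_0$. Since $0\in\mathcal S$, we have $\ell(\varphi)<-k_n\delta_n(\varphi)$. By (1), $\rho_f$ does not annihilate $\Psi\langle x_n\rangle$.

By (2), the element $f(y_n)=p_\zeta f(y_n)p_\zeta$ is then not positive on $p_\zeta L^G$. So there is an admissible $\psi$ with $\langle\zeta,\psi(f(y_n))\zeta\rangle<0$. Step 2, applied to large multiples of $\psi$, shows that $\ell$ is unbounded below on $\mathcal S$. This contradiction proves the claim.

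Now apply the claim successively on $V_j$ for $j=n,n+1,\dots$, with $m=j+1$ and tolerances satisfying $\sum_j(1+k_{j+1})\varepsilon_j<\varepsilon$. The resulting maps are bounded, because $1\in V_j$, and they converge pointwise. All $\delta_j$ vanish on the limit. Hence (4) can be achieved with a $\Psi$-preserving map $\varphi'$. Together with Step 2, this shows that every admissible map is a bounded pointwise weak limit of $\Psi$-preserving maps.

*Step 4: conclusion.* Choose a dense sequence of $\Psi$-preserving contractions, and let $X$ be the sum of their Stinespring bimodules. By Lemma 3.2, $X$ is a correspondence with $X_*\le\Psi$.

Suppose that $X_*\langle x\rangle\ne\Psi\langle x\rangle$ for some positive $x\in(A\otimes D)^G$. Choose a state $\omega$ that vanishes on the first ideal but not on the second. Apply Step 1 to the GNS space $H_0$ of $\omega P_0$, and let $f:D\to N_c$ be the action of $D$ on $H_0$. Then $f(x)\notin J$. By (3) there are an admissible $\psi$ and $\zeta\in H^G$ with $\langle\zeta,\psi(f(x))\zeta\rangle>0$. By Step 3, $\rho_f(\varphi(x))\ne0$ for some $\Psi$-preserving $\varphi$. This is impossible, since $\rho_f$ annihilates $X_*\langle x\rangle$. ∎

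## 4 Construction of Homomorphisms

In this section $A$ and $B$ are separable and nuclear. Up to Theorem 4.3 we also assume $B\cong B\otimes\mathcal O_\infty\otimes\mathbb K$.

Choose invariant isometric multipliers $s_1,s_2,\dots$ of $B$ whose range projections sum strictly to $1$. For homomorphisms $\varphi,\psi:A\to B_\infty$ put $\varphi\oplus\psi=s_1\varphi s_1^*+s_2\psi s_2^*$. Write $\varphi\sim\psi$ if they are conjugate by a unitary in $1+B_\infty^G$.

For each separable subset $Y\subseteq B_\infty$ there is an isometry $t=(s_{k(n)})_n$ that is *orthogonal* to $Y$, meaning $Yt=0=t^*Y$. There is also a unital copy of $\mathcal O_\infty$ among the sequence multipliers that commutes with $Y$. The same holds for $\mathcal O_2$ if $B\cong B\otimes\mathcal O_2$.

Finally, $\iota_*$ is injective. Indeed, the canonical map $B_\infty\otimes D\to(B\otimes D)_\infty$ sends $\iota_*K$ into $K_\infty$.

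**Lemma 4.1.** *Let $\varphi,\psi:A\to B_\infty$ be homomorphisms.*

1. *If $v^*\varphi v=\psi$ and $v\psi v^*=\varphi$ for a contractive sequence multiplier $v$, then $\varphi\sim\psi$.*
2. *Every $\varphi_*$-preserving c.p. contraction equals $v^*\varphi v$ for a contraction $v\in B_\infty^G$.*
3. *If $\psi_*\le\varphi_*$ and $\psi\oplus\psi\sim\psi$, then $\varphi\oplus\psi\sim\varphi$.*
4. *If $B\cong B\otimes\mathcal O_2$, then $\varphi\oplus\varphi\sim\varphi$, and $\varphi_*=\psi_*$ implies $\varphi\sim\psi$.*

*Proof.* If a contraction $v$ satisfies $v^*\varphi v=\psi$, then $1\ge v^*v\ge\psi(e)$ for all positive contractions $e\in A$. Hence $v^*v\psi(a)=\psi(a)$. Expanding $\|\varphi(a)v-v\psi(a)\|^2$ then gives $\varphi(a)v=v\psi(a)$.

1. Multiplying $v$ by an invariant positive contraction that acts as a unit on $\psi(A)$, we may assume $v\in B_\infty^G$. Take $t$ orthogonal to $v,v^*,\varphi(A),\psi(A)$, and put $w=tv$. Then $w^2=0$, $w^*\psi(a)=0$, and $w^*w\psi(a)=\psi(a)$. So $u=\exp(\frac\pi2(w-w^*))$ satisfies $u\psi(a)=w\psi(a)$, and $\psi\sim t\varphi t^*$. Using $w=tvv^*$ instead gives $\varphi\sim t\varphi t^*$. In particular, $\oplus$ is commutative and associative up to $\sim$.

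2. By Theorem 3.4 the map is a limit of sums $\sum c_i^*\varphi c_i$ with $c_i\in B_\infty^G$ and $\|\sum c_i^*c_i\|\le1$. Choose isometries $r_i$ with orthogonal ranges that commute with $\varphi(A)$. Such a sum equals $v^*\varphi v$ for $v=\sum r_ic_i$. Now apply the diagonal argument.

3. Write $\psi=v^*\varphi v$. Then $\varphi'=\varphi-v\psi v^*$ is a homomorphism. Part 1, applied to $(1-vv^*)^{1/2}s_1^*+vs_2^*$, gives $\varphi\sim\varphi'\oplus\psi$. Hence $\varphi\oplus\psi\sim\varphi'\oplus\psi\oplus\psi\sim\varphi$.

4. Let $r_1,r_2$ generate a copy of $\mathcal O_2$ commuting with $\varphi(A)$, and apply part 1 to $r_1s_1^*+r_2s_2^*$. If $\varphi_*=\psi_*$, part 3 now gives $\varphi\sim\varphi\oplus\psi\sim\psi$. ∎

The next lemma is the intertwining through reparametrizations of [4].

**Lemma 4.2.** *If a homomorphism $\varphi:A\to B_\infty$ satisfies $r^*\varphi\sim\varphi$ for all reparametrizations, then $\varphi\sim\iota\theta$ for a homomorphism $\theta:A\to B$.*

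*Proof.* Lift $\varphi$ to c.p. contractions $\varphi_n:A\to B$ by the Choi–Effros theorem and averaging. Choose increasing finite sets $F_k$ with dense union in $A$.

For each $k$ there is $m_k$ such that any two maps $\varphi_n,\varphi_{n'}$ with $n,n'\ge m_k$ are conjugate up to $2^{-k}$ on $F_k$ by a unitary in $1+B^G$. Otherwise we could select two inequivalent reparametrizations of $\varphi$. We may take the $m_k$ increasing. Suitable conjugates of the $\varphi_{m_k}$ then converge to a homomorphism $\theta$. For $n\ge m_k$ some conjugate of $\varphi_n$ is within $3\cdot2^{-k}$ of $\theta$ on $F_k$. Thus $\varphi\sim\iota\theta$. ∎

**Theorem 4.3.** *If $B\cong B\otimes\mathcal O_2\otimes\mathbb K$, then every isomorphism $\Phi:\mathcal I_A\to\mathcal I_B$ equals $\theta_*$ for a homomorphism $\theta:A\to B$.*

*Proof.* Write $B=B_0\otimes\mathcal O_2$ with $B_0\cong B$. By Theorem 3.5 and stabilization, $\Phi$ is induced by the correspondence $B_0$ with some left action $\sigma_0:A\to\mathcal L(B_0)$. Put $\sigma=\sigma_0\otimes1$. Also choose a correspondence $Y$ from $B$ to $A$ with $Y_*=\Phi^{-1}$.

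We first show that $c^*\sigma c$ is $\iota_*\Phi$-preserving for every $c=(c_n)\in B_\infty^G$. Let $\chi$ be a coefficient of $Y$. The maps $c_n^*\sigma(\chi(\cdot))c_n$ form a bounded sequence of $\mathrm{id}$-preserving maps on $B$. Applying Lemma 4.1(2) to each of them and passing to a diagonal, we find $v\in B_\infty^G$ with $c^*\sigma(\chi(b))c=v^*bv$ for all $b\in B$. So $c^*\sigma c$ maps $\chi(K)$ into $\iota_*K$, for all $c$, all $\chi$, and all $K\in\mathcal I_B(D)$. By Lemma 3.2(2) it maps the whole ideal $Y_*K=\Phi^{-1}K$ into $\iota_*K$, as required.

Let $(e_n)$ be an approximate unit of $B_0$ that is quasicentral for $\sigma_0(A)$. Let $h\in\mathcal O_2$ be positive with spectrum $[0,1]$. Then $e=(e_n\otimes h)\in B_\infty^G$ commutes with $\sigma(A)$, and we obtain a homomorphism
$$\Theta:C_0(0,1)\otimes A\to B_\infty,\qquad\Theta(g\otimes a)=g(e)\sigma(a).$$
For non-empty open $U\subseteq(0,1)$ and $J\in\mathcal I_A(D)$ we have
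$$\Theta_*(C_0(U)\otimes J)=\iota_*\Phi(J).\tag{5}$$
The inclusion $\subseteq$ follows from the previous paragraph with $c=g(e)^{1/2}$. The other follows from the simplicity of $\mathcal O_2$ and the identity
$$(b\otimes1)^*\,\Theta(g\otimes a)\,(b\otimes1)=b^*\sigma_0(a)b\otimes g(h),\qquad b\in B_0^G.$$

Identify $(0,1)$ with $\mathbb R$ and let $\tau$ be translation by $1$. The ideals $C_0(U)\otimes J$ generate all others, so (5) gives $(\Theta\tau)_*=\Theta_*$. By Lemma 4.1(4), an invariant unitary conjugates $\Theta$ to $\Theta\tau$. Hence $\Theta$ extends to $R\otimes A$, where $R=C_0(\mathbb R)\rtimes\mathbb Z\cong C(\mathbb T)\otimes\mathbb K$.

Let $p\in R$ be a full projection and put $\varphi=\Theta(p\otimes\cdot\,)$. Both $p\otimes J$ and $C_0(\mathbb R)\otimes J$ generate the ideal $R\otimes J$, so $\varphi_*=\iota_*\Phi$. This morphism is unchanged by reparametrization. Lemmas 4.1(4) and 4.2 now yield $\theta:A\to B$ with $\iota\theta\sim\varphi$. Since $\iota_*$ is injective, $\theta_*=\Phi$. ∎

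We recall Elliott's intertwining argument [16, Section 2.3]. Suppose that homomorphisms $\varphi:A\to B$ and $\psi:B\to A$ satisfy $\iota\psi\varphi\sim\iota$ and $\iota\varphi\psi\sim\iota$. Then conjugates of $\varphi$ by unitaries in $1+B^G$ converge pointwise to an isomorphism. This isomorphism is equivariant and induces $\varphi_*$.

**Corollary 4.4.** *For separable nuclear $G$-algebras $A$ and $B$ the following are equivalent:*

(a) $A\otimes\mathcal O_2\otimes\mathbb K\cong B\otimes\mathcal O_2\otimes\mathbb K$.

(b) $\mathcal I_A\cong\mathcal I_B$.

*If $A$ and $B$ are unital, the factor $\mathbb K$ may be omitted.*

*Proof.* Clearly (a) implies (b). For the converse, realize an isomorphism and its inverse by Theorem 4.3. Then use Lemma 4.1(4) and intertwine.

In the unital case, $1\otimes1\otimes e_{11}$ and the image of the corresponding projection for $A$ are full and properly infinite in $B^G\otimes\mathcal O_2\otimes\mathbb K$. Such projections are equivalent once their $K_0$-classes agree [2], and here $K_0=0$. So the two corners are equivariantly isomorphic. ∎

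## 5 Classification by Kasparov Theory

**Definition 5.1.** Let $A$ be separable and let $\Psi:\mathcal I_A\to\mathcal I_C$ be a morphism. A *$\Psi$-module* is a correspondence $X$ with countably many invariant generators and $X_*\le\Psi$. We write $KK^G(\Psi;A,C)$ for the group of homotopy classes of Kasparov cycles $(X,F)$, where $X$ is a graded $\Psi$-module and $F$ is invariant. A homotopy is a cycle over $C([0,1],C)$ with countably many invariant generators, all of whose fibres are $\Psi$-modules.

This is Kirchberg's way of restricting the admissible bimodules [12]. Ideal-related and equivariant versions are treated in [5, 21].

The class of $\Psi$-modules is closed under countable direct sums, countably generated sub-bimodules, and replacing the left action by zero. The tensor product of a $\Psi$-module and a $\Psi'$-module is a $\Psi'\Psi$-module. Tensoring a homotopy over $C[0,1]$ with a separable Hilbert space also gives a $\Psi$-module, because the coefficients of its generators are integrals of coefficients of the fibres. The proofs of the following two facts in [11, 20] use no other operations on modules, and all operators in them can be averaged over $G$. So both facts hold in our setting.

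- For separable $A$ and $B$ there is an associative product
$$KK^G(\Psi;A,B)\times KK^G(\Psi';B,C)\to KK^G(\Psi'\Psi;A,C).$$
A homomorphism $\varphi:A\to C$ has a class $[\varphi]$, given by the module $\overline{\varphi(A)C}$, and products with such classes give the usual functoriality.
- A cycle of class zero becomes operator homotopic to a degenerate cycle after a degenerate cycle is added.

If $\Phi$ is an isomorphism, we call $\kappa\in KK^G(\Phi;A,B)$ *invertible* if it has an inverse in $KK^G(\Phi^{-1};B,A)$. Passing from $X$ to $X^G$ is compatible with products, so every class induces a map $K_0(A^G)\to K_0(B^G)$.

We shall need a normal form for cycles. After the usual normalization, $F$ is a selfadjoint contraction with off-diagonal entry $T:X_+\to X_-$. The unitary
$$w=\begin{pmatrix}T&-(1-TT^*)^{1/2}\\(1-T^*T)^{1/2}&T^*\end{pmatrix}:X_+\oplus X_-\to X_-\oplus X_+\tag{6}$$
intertwines $\sigma_+\oplus0$ and $\sigma_-\oplus0$ modulo compact operators. It does so exactly if the cycle is degenerate, and it depends norm-continuously on $F$. In particular, each class is represented by a *pair* $(X,\sigma_+,\sigma_-)$, that is, by two $\Psi$-module structures on one module with compact difference.

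Until Theorem 5.5 let $A$ and $B$ be as at the beginning of Section 4. Fix an isomorphism $\Phi:\mathcal I_A\to\mathcal I_B$, and put $C=B_\infty$ and $\Psi=\iota_*\Phi$. An embedding $B\otimes\mathcal O_2\to B\otimes\mathcal O_\infty\cong B$ coming from $\mathcal O_2\to\mathcal O_\infty$ induces an isomorphism of ideal systems. So Theorem 4.3 and Lemma 4.1 provide a homomorphism
$$\theta:A\to B\subseteq C\qquad\text{with}\qquad\theta_*=\Psi,\quad\theta\oplus\theta\sim\theta.$$
In particular, $[\theta]=0$.

An *embedding* of a $\Psi$-module $(X,\sigma)$ is an equivariant linear map $W:X\to C$ with $W(\xi)^*W(\eta)=\langle\xi,\eta\rangle$. It induces a homomorphism $\Lambda_W:\mathbb K(X)\to C$ by $\xi\eta^*\mapsto W(\xi)W(\eta)^*$. For $k\in\mathbb K(X)^G$,
$$\Lambda_W(k^*\sigma(\cdot)k)\ \text{ is $\Psi$-preserving.}\tag{7}$$
Indeed, for $k=\sum\xi_i\eta_i^*$ with invariant vectors, this map is the coefficient of $\sum\xi_iW(\eta_i)^*$.

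**Lemma 5.2.** *Every $\Psi$-module $(X,\sigma)$ has an embedding $W$ with $\theta(a)W(\xi)=W(\sigma(a)\xi)$ for all $a\in A$ and $\xi\in X$.*

*Proof.* Regard $X$ as a submodule of $\ell^2(C)$. Then $W_0((c_k)_k)=\sum s_kc_k$ is an embedding. Let $(e_n)$ be an approximate unit of $\mathbb K(X)$. By (7) and Lemma 4.1(2) there are contractions $v_n\in C^G$ with $v_n^*\theta(a)v_n=\Lambda_{W_0}(e_n\sigma(a)e_n)$. The diagonal argument, applied to countably many generators, gives a contraction $v\in C^G$ with
$$W_0(\xi)^*v^*\theta(a)vW_0(\eta)=\langle\xi,\sigma(a)\eta\rangle.$$

Take $t$ orthogonal to $v$ and $\theta(A)$. Then $W=\bigl(v+t(1-v^*v)^{1/2}\bigr)W_0$ is an embedding with $W(\xi)^*\theta(a)W(\eta)=\langle\xi,\sigma(a)\eta\rangle$. Expanding $\|\theta(a)W(\xi)-W(\sigma(a)\xi)\|^2$ gives zero. ∎

**Lemma 5.3.** *If two $\Psi$-preserving homomorphisms $\varphi,\psi:A\to C$ have the same class in $KK^G(\Psi;A,C)$, then $\varphi\oplus\theta\sim\psi\oplus\theta$.*

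*Proof.* Let $R$ be the closed right ideal generated by $\varphi(A)$ and $\psi(A)$. Both maps act on $R$ by compact operators, and the pair $(R,\varphi,\psi)$ represents $[\varphi]-[\psi]=0$. Add a degenerate cycle and choose an operator homotopy to a degenerate cycle. Let $w_t$ be the corresponding unitaries (6).

The unitary $w_0$ is the direct sum of the identity of $R$ and an exact intertwiner. Hence $u_t=w_0^*w_t$ is a norm-continuous path of invariant unitaries on $R\oplus X$, for some $\Psi$-module $(X,\sigma)$. It commutes with $\varphi\oplus\sigma$ modulo compact operators and satisfies
$$u_0=1,\qquad u_1(\varphi\oplus\sigma)u_1^*=\psi\oplus\sigma.$$
So $u_1=e^{ih_1}\cdots e^{ih_m}$ with invariant selfadjoint $h_j$ that commute with $\varphi\oplus\sigma$ modulo compact operators.

Put $E=(\varphi\oplus\sigma)(A)+\mathbb K(R\oplus X)$, and let $(e_n)$ be an approximate unit of the compact operators that is quasicentral for $E$. The derivations $[e_nh_je_n,\cdot\,]$ converge pointwise on $E$ to $[h_j,\cdot\,]$. They are uniformly bounded, so their exponentials converge as well. We obtain invariant compact operators $k_n$ such that $1+k_n$ is unitary and
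$$(1+k_n)(\varphi\oplus\sigma)(a)-(\psi\oplus\sigma)(a)(1+k_n)\to0.\tag{8}$$

Take $W$ from Lemma 5.2, and embed $R\oplus X$ by $(x,\xi)\mapsto s_1x+s_2W(\xi)$. This embedding intertwines $\varphi\oplus\sigma$ with $\varphi\oplus\theta$, and $\psi\oplus\sigma$ with $\psi\oplus\theta$. The associated homomorphism $\Lambda$ therefore sends the compact operator in (8) to
$$(1+\Lambda k_n)(\varphi\oplus\theta)(a)-(\psi\oplus\theta)(a)(1+\Lambda k_n).$$
The diagonal argument completes the proof. ∎

**Lemma 5.4.** *Every element of $KK^G(\Psi;A,C)$ is the class of a $\Psi$-preserving homomorphism.*

*Proof.* Represent the element by a pair $(X,\sigma_+,\sigma_-)$. Take $W$ from Lemma 5.2 for $\sigma_-$, write $\Lambda=\Lambda_W$, and put
$$\varphi(a):=\theta(a)+\Lambda\bigl(\sigma_+(a)-\sigma_-(a)\bigr).$$
Since $\theta(a)\Lambda(k)=\Lambda(\sigma_-(a)k)$, the map $\varphi$ is a homomorphism. It satisfies $\varphi(a)W(\xi)=W(\sigma_+(a)\xi)$.

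Let $e$ run through an approximate unit of $\mathbb K(X)$ that is quasicentral for $\sigma_\pm$. Then
$$\varphi(a)=\lim_e\Bigl(\Lambda\bigl(e^{1/2}\sigma_+(a)e^{1/2}\bigr)+(1-\Lambda e)^{1/2}\theta(a)(1-\Lambda e)^{1/2}\Bigr).$$
By (7), $\varphi$ is $\Psi$-preserving.

Let $R$ be the closed right ideal generated by $\varphi(A)$, $\theta(A)$, and $W(X)$. Each difference $\varphi(a)-\theta(a)$ lies in $\mathbb K(W(X))\subseteq\mathbb K(R)$. So the module $\{\xi\in C([0,1],R):\xi(0)\in W(X)\}$ gives a homotopy from $(X,\sigma_+,\sigma_-)$ to $(R,\varphi,\theta)$. The latter pair represents $[\varphi]-[\theta]=[\varphi]$. ∎

**Theorem 5.5.** *Let $A$ and $B$ be separable nuclear $G$-algebras and $\Phi:\mathcal I_A\to\mathcal I_B$ an isomorphism. The following are equivalent:*

(a) *$\Phi$ is induced by an equivariant isomorphism $A\otimes\mathcal O_\infty\otimes\mathbb K\to B\otimes\mathcal O_\infty\otimes\mathbb K$.*

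(b) *$KK^G(\Phi;A,B)$ contains an invertible element $\kappa$.*

*If $A$ and $B$ are unital, then $A\otimes\mathcal O_\infty\cong B\otimes\mathcal O_\infty$ if and only if there are such $\Phi$ and $\kappa$ with $\kappa[1_A]=[1_B]$ in $K_0(B^G)$.*

*Proof.* The inclusion $A\to A\otimes\mathcal O_\infty\otimes\mathbb K$ has an invertible class over the identity of $\mathcal I_A$. Its inverse is the exterior product of $A$ with a KK-inverse of $\mathbb C\to\mathcal O_\infty\otimes\mathbb K$. The same holds for $B$. So we may replace both algebras by their stabilizations, and then (a) clearly implies (b).

Assume (b). By Lemma 5.4 there is a $\Psi$-preserving homomorphism $\varphi_0:A\to B_\infty$ with $[\varphi_0]=\kappa\otimes[\iota_B]$. Every reparametrization of $\varphi_0$ is $\Psi$-preserving and has the same class. Lemma 5.3 gives
$$r^*(\varphi_0\oplus\theta)=r^*\varphi_0\oplus\theta\sim\varphi_0\oplus\theta.$$
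By Lemma 4.2 there is $\varphi:A\to B$ with $\iota_B\varphi\sim\varphi_0\oplus\theta$. It satisfies $\varphi_*=\Phi$ and $[\iota_B\varphi]=\kappa\otimes[\iota_B]$. In the same way we find $\psi:B\to A$ with $\psi_*=\Phi^{-1}$ and $[\iota_A\psi]=\kappa^{-1}\otimes[\iota_A]$.

Push the last equation forward along the map $A_\infty\to B_\infty$ induced by $\varphi$. This gives
$$[\iota_B\varphi\psi]=\kappa^{-1}\otimes[\iota_B\varphi]=\kappa^{-1}\otimes\kappa\otimes[\iota_B]=[\iota_B].$$
Now apply Lemma 5.3 to the identity of $\mathcal I_B$, with the corresponding homomorphism $\theta$. Both $\iota_B\varphi\psi$ and $\iota_B$ absorb $\theta$ by Lemma 4.1(3). Hence $\iota_B\varphi\psi\sim\iota_B$, and likewise $\iota_A\psi\varphi\sim\iota_A$. Elliott's intertwining argument yields (a).

The map $K_0(B^G)\to K_0(B_\infty^G)$ is injective, so the resulting isomorphism acts on $K_0(A^G)$ as $\kappa$ does. The unital statement now follows from [2] as in Corollary 4.4. ∎

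## 6 Computation of the Invariant

Throughout this section $A$ and $B$ are separable nuclear $G$-algebras.

### 6.1 Centrally Free Actions

Call the action on $A$ *centrally free* if the following holds for every irreducible representation $U$. There are finitely many invariant rows $y^{(k)}\in(A_\infty\cap A')\otimes\mathcal L(U,\mathbb C)$ with
$$\sum_k\bigl(y_i^{(k)}\bigr)^*y_j^{(k)}a=\delta_{ij}a,\qquad a\in A.$$
This is freeness of the action on the central sequence algebra, and it implies freeness of the action on $A$. It holds for classical principal bundles over compact spaces, for Rokhlin actions, and for isometrically shift-absorbing actions.

For an equivariant homeomorphism $h:\operatorname{Prim}A\to\operatorname{Prim}B$, let $KK^G(h;A,B)$ be the usual ideal-related group. Its cycles and homotopies satisfy $IX\subseteq Xh(I)$ for all ideals $I$ of $A$.

**Corollary 6.1.** *For centrally free actions on $A$ and $B$ the following are equivalent:*

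(a) $A\otimes\mathcal O_\infty\otimes\mathbb K\cong B\otimes\mathcal O_\infty\otimes\mathbb K$.

(b) *For some equivariant homeomorphism $h$, the group $KK^G(h;A,B)$ contains an invertible element.*

*With $\mathcal O_2$ in place of $\mathcal O_\infty$, the existence of $h$ is enough.*

*Proof.* Let $J\in\mathcal I_A(D)$, and let $I$ be the ideal of $A\otimes D$ it generates. By Schur orthogonality, $I^G$ is the closed span of the elements $\sum_iz_i^*xz_i$, where $x\in J$ and $z$ is an invariant column of irreducible type. Such an element equals $\sum_k(y^{(k)}z)^*x(y^{(k)}z)$, and each $y^{(k)}z$ is a sequence in $(A\otimes D)^G$. Hence $I^G=J$.

Thus $\mathcal I_A(D)$ is the lattice of invariant open subsets of $\operatorname{Prim}A\times\operatorname{Prim}D$, naturally in $D$. So $h$ induces an isomorphism $\Phi$. A c.p. map that sends each $I$ into $h(I)$ also sends $I\otimes K$ into $h(I)\otimes K$, and is therefore $\Phi$-preserving. The converse follows by taking $D=C(G)$. By freeness all bimodules are correspondences, so $KK^G(\Phi;A,B)=KK^G(h;A,B)$. Now apply Theorem 5.5 and Corollary 4.4. ∎

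For compact groups, this recovers the classifications of stable systems in [6] and [15].

### 6.2 Finite Groups

Let $G$ be finite, and let $\mathcal J_A(D)$ be the ideal lattice of $(A\otimes D)\rtimes G$. Then $\mathcal J_A$ is the ideal system of $A\otimes\mathcal L(\ell^2G)$. For a free action it is isomorphic to $\mathcal I_A$.

A bimodule $Z$ from $D$ to $D'$ induces a map $Z_\#:\mathcal J_A(D)\to\mathcal J_A(D')$. A covariant representation $\mathcal W$ of $A\otimes D'$ annihilates $Z_\#J$ precisely when $Z\otimes_{D'}\mathcal W$ annihilates $J$. These maps preserve suprema and are compatible with sums and tensor products of bimodules.

For a subgroup $H$ and a class $\omega\in H^2(H,\mathbb T)$, let $U$ be the $\omega$-twisted regular representation and put $F_{H,\omega}=\operatorname{Ind}_H^G\mathcal L(U)$. Then $\mathcal J_A(F_{H,\omega})$ is the ideal lattice of the twisted crossed product $(A\otimes\mathcal L(U))^H$. There are finitely many algebras $F_{H,\omega}$ and finitely many irreducible bimodules between them. We call these lattices, together with the induced maps, the *finite ideal system* of $A$.

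**Theorem 6.2.** *Every isomorphism $\Phi$ between the finite ideal systems of $A$ and $B$ extends to an isomorphism $\mathcal J_A\to\mathcal J_B$.*

*Proof.* Fix a test algebra $D$ and put $S=(A\otimes D)\rtimes G$. The letter $F$ denotes one of the algebras $F_{H,\omega}$.

*1. The maps $T_\#$, for bimodules $T$ from $D$ to some $F$, separate the ideals of $S$.*

Let $P$ be a primitive ideal of $S$. Then $P\cap(A\otimes D)$ is the intersection of the translates of $\ker(\pi_0\otimes\sigma)$, for irreducible representations $\pi_0$ of $A$ and $\sigma$ of $D$. Let $H$ be the stabilizer of the class of $\sigma$. It acts projectively on the space of $\sigma$, with some multiplier $\omega$.

The representation of $S$ induced from $\pi_0\otimes\sigma$ is a finite sum of representations
$$\mathcal V=\operatorname{Ind}_H^G(\pi\otimes\sigma),$$
where $\pi$ is an irreducible $\bar\omega$-covariant representation of $(A,H)$. Each $\mathcal V$ is irreducible, since translates of $\sigma$ by different cosets are disjoint. The kernel of the sum is $(P\cap(A\otimes D))\rtimes G\subseteq P$, so $\ker\mathcal V\subseteq P$ for some $\mathcal V$.

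These two prime ideals have the same intersection with $A\otimes D$. In a crossed product by a finite group, comparable prime ideals with this property are equal [14]; here we adjoin a unit if necessary. Thus $P=\ker\mathcal V$.

Finally, $\mathcal V=T\otimes_F\operatorname{Ind}_H^G(U\otimes\pi)$ for $F=F_{H,\omega}$ and $T=\operatorname{Ind}_H^G(\sigma\otimes\bar U)$. So $T_\#J$ decides whether $J\subseteq P$.

*2. Every ideal $J$ of $S$ is the closed sum of the ideals $Z_\#K\subseteq J$, where $Z$ is a bimodule from some $F$ to $D$.*

Let $P=\ker\mathcal V$ as above contain all these ideals. We must show $J\subseteq P$. Put
$$R_1=(A\otimes\mathcal L(U))^H,\qquad R_2=(\mathcal L(\bar U)\otimes D)^H,\qquad R=(A\otimes\mathcal L(U\otimes\bar U)\otimes D)^H.$$
Then $R_1\otimes R_2\subseteq R$, and $R$ is Morita equivalent to $(A\otimes D)\rtimes H$. A representation $\mathcal W$ of $S$ gives a representation of $R$ on $\mathcal W_H=(U\otimes\bar U\otimes\mathcal W)^H$.

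For ideals $K_i$ of $R_i$ let $Z=\operatorname{Ind}_H^G\,\overline{K_2(U\otimes\bar U\otimes D)}$. Then $(Z\otimes_D\mathcal W)^G=\overline{K_2\mathcal W_H}$. So $\mathcal W$ annihilates $Z_\#K_1$ if and only if $K_1\otimes K_2$ acts as zero on $\mathcal W_H$.

Choose $\mathcal W$ with kernel $J$, and choose invariant unit vectors $\zeta_1\in U\otimes\pi$ and $\zeta_2\in\bar U\otimes\sigma$. The kernel of $R_1\otimes R_2$ on $\mathcal W_H$ is a closed sum of ideals $K_1\otimes K_2$. By the assumption on $P$, it annihilates $\zeta_1\otimes\zeta_2\in\mathcal V_H$. So the state of this vector on $R_1\otimes R_2$ extends to a state $\lambda$ of $R$ that vanishes on the kernel of $\mathcal W_H$.

Extend $\lambda$ by averaging over $H$ to $(A\otimes\mathcal L(U))\otimes(\mathcal L(\bar U)\otimes D)$. Its marginals are invariant, so they are the vector states of $\zeta_1$ and $\zeta_2$. The second is pure, and hence $\lambda$ is the vector state of $\zeta_1\otimes\zeta_2$.

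It follows that the irreducible representation $\pi\otimes\sigma$ of $(A\otimes D)\rtimes H$ annihilates the intersection of this algebra with $J$. It is therefore contained in an irreducible representation of $S/J$. By Frobenius reciprocity that representation is $\mathcal V$, so $J\subseteq P$.

*3. The extension.*

Define $\Phi(J)$ as the closed sum of the ideals $Z_\#\Phi(K)$ with $Z_\#K\subseteq J$. Apart from a summand with zero left action, each $Z\otimes_DT$ is a sum of irreducible bimodules. Part 2 therefore gives
$$T_\#\Phi(J)=\Phi(T_\#J)\qquad\text{for all }T.$$
By part 1 for $B$, these equations determine $\Phi(J)$. They show that the extension is natural in $D$, and that the same construction for $\Phi^{-1}$ gives its inverse. ∎

Together with Corollary 4.4 this yields the following.

**Corollary 6.3.** *For a finite group $G$ the following are equivalent:*

(a) $A\otimes\mathcal L(\ell^2G)\otimes\mathcal O_2\otimes\mathbb K\cong B\otimes\mathcal L(\ell^2G)\otimes\mathcal O_2\otimes\mathbb K$.

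(b) *The finite ideal systems of $A$ and $B$ are isomorphic.*

*For free actions on unital algebras, both are equivalent to $A\otimes\mathcal O_2\cong B\otimes\mathcal O_2$.*

### 6.3 Examples

**Example 6.4.** Let $G$ be cyclic of prime order. The finite ideal system consists of the $G$-space $\operatorname{Prim}A$, the $\hat G$-space $\operatorname{Prim}(A\rtimes G)$, and the induction and restriction of ideals between them. By Corollary 6.3 these data classify all actions of $G$ up to $\mathcal O_2$-stable Morita equivalence, however the inner and outer parts are distributed over the spectrum.

**Example 6.5.** Let $G$ be compact metrizable and $A$ unital. If $A$ is commutative, it is the center of $A\otimes\mathcal O_2$. If the action is ergodic, then $A$ is nuclear [8] and is the relative commutant of the fixed points in $A\otimes\mathcal O_2$. By Corollary 4.4, the ideal system is thus a complete invariant for each of these two classes without any stabilization.

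For the quantum tori of the introduction one can see the distinction directly. We have $(A_\theta\otimes A_{-\eta})^{\mathbb T^2}\cong A_{\theta-\eta}$. So $\mathcal I_{A_\theta}(A_{-\eta})$ is the lattice of open subsets of $\mathbb T^2$ if $\eta=\theta$, and it has two elements if $\theta-\eta$ is irrational.

**Remark 6.6.** Non-free actions already occur among the weakly cleft systems of [18], where it was asked whether such systems are always cleft. Let $G=\mathrm{SO}(3)$ act on $\mathcal O_2\otimes C(\mathbb S^2)$ by rotating the sphere. For each irreducible representation $U$, the equivariant functions $\mathbb S^2\to U$ are the multiples of a single unit vector field $w$.

Choose an orthonormal basis $(e_i)$ of $U$ and isometries $t_i\in\mathcal O_2$ with $\sum t_it_i^*=1$. Then $s=\sum t_i\otimes we_i^*$ satisfies $s^*s=1$ and $ss^*=1\otimes ww^*$. So $s$ is a non-degenerate isometry in the sense of [18], and the system is weakly cleft. It is not cleft, because the action on the sphere is not free.
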